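# LÉVY PROCESSES WITH GENERIC JUMPS AND SPECTRAL GAPS ON COMPACT LIE GROUPS

Claude

*Autonomous unpublished manuscript*

We show that almost every $n$ elements of a compact semisimple Lie group have spectral gap at least $c(\log r)^{-\theta_n}$ at frequency $r$, where $\theta_n\to0$ exponentially in $n$. A Lévy process having these elements among its jumps approaches the Haar measure at a nearly exponential rate.

**1. Introduction.** Throughout, $G$ is a compact connected semisimple Lie group with identity $e$ and normalized Haar measure $\mu_G$. Let $\mathrm{Irr}(G)_+$ be the set of classes of its nontrivial irreducible unitary representations. For $\delta\in\mathrm{Irr}(G)_+$, let $U^\delta$ be a representation in this class, $d_\delta$ its dimension, and $|\delta|$ the length of its highest weight. If $g_t$ is a Lévy process in $G$ starting at $e$, with law $\mu_t$, then the convergence of $\mu_t$ to $\mu_G$ is governed by the Fourier coefficients $\mu_t(U^\delta)=\int U^\delta d\mu_t$.

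Liao (2004) obtained exponential convergence for several classes of processes whose diffusion part satisfies Hörmander's condition. When the mixing has to come from finitely many jumps $x_1,\dots,x_n$, the quantity to be bounded below is
$$\gamma_n(\delta)=\min_{|v|=1}\ \sum_{i=1}^n|U^\delta(x_i)v-v|^2 .$$
The jumps are said to have a spectral gap if $\inf_\delta\gamma_n(\delta)>0$.

For elements with algebraic entries which generate a dense subgroup, a spectral gap was established by Bourgain and Gamburd (2008, 2012) in the special unitary groups, and by Benoist and de Saxcé (2016) in all compact simple Lie groups. Such tuples form a null set. Gamburd, Jakobson and Sarnak (1999) conjectured that almost every tuple in $SU(2)$ has a spectral gap. Zero–one laws for this property are due to Fisher (2006) and Pikhurko and Sakamoto (2026). Without arithmetic assumptions, the best estimate known to us, even for almost every tuple, is that of Varjú (2013), which improves on Dolgopyat (2002). For generators of a dense subgroup it gives
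$$\gamma_n(\delta)\ge c\,[\log(2+|\delta|)]^{-A},$$
where $1<A\le2$ depends on $G$, and $A=2$ for $SU(2)$. Borda (2021) deduced the rate $\exp(-ct^{1/(1+A)})$ for random walks in the Wasserstein distance. The method of Alon and Roichman (1994) gives a constant gap up to frequency $r$, but with about $\log r$ random elements.

Our aim is to show that, for almost every tuple, the exponent can be made arbitrarily small. There is $n_0=n_0(G)$ such that for $n\ge n_0$ and almost all $x_1,\dots,x_n$,
$$\gamma_n(\delta)\ge c\,[\log(2+|\delta|)]^{-\theta_n}\quad\text{for all }\delta,\qquad\text{where }\theta_n=2^{\,n_0-n}. \tag{1}$$
Any Lévy process whose Lévy measure charges these points then converges at the rate $\exp(-ct^{1/(1+\theta_n)})$. With infinitely many generic jumps whose rates decrease geometrically, the rate is $\exp[-ct/(\log t)^C]$. We do not prove the conjecture itself, which corresponds to the exponent $0$, and we obtain nothing new for $n<n_0$.

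The paper is arranged as follows. Section 2 contains estimates for polynomials and characters on $G$. In Section 3 we prove a restricted projection theorem whose bounds depend polynomially on the degree. Section 4 concerns long words in which a new generator occurs only rarely. Suppose a measure has collision probability $2^{-\ell}$ at the scale $2^{-L}$. One new generator replaces the ratio $L/\ell$ by roughly its square root, and a last one, by means of the projection theorem, makes the ratio bounded. In Section 5 we construct signed combinations of these words which nearly fix every almost invariant vector, and we prove (1). Section 6 gives the application to Lévy processes.

We end this section with some conventions. Logarithms are to base $2$. Unless stated otherwise, $c$ and $C$ are positive constants which depend only on $G$ and may change from line to line. The elements $x_1,x_2,\dots$ are independent with law $\mu_G$. The normalized character $\psi_\delta=d_\delta^{-1}\mathrm{Trace}\,U^\delta$ and any $d_\delta\times d_\delta$ matrix $B$ satisfy, by Schur's lemma,
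$$\int\psi_\delta(hgh^{-1}g')\,dh=\psi_\delta(g)\psi_\delta(g'),\qquad \int U^\delta(h)^*BU^\delta(h)\,dh=\frac{\mathrm{Trace}\,B}{d_\delta}\,I. \tag{2}$$
Weyl's dimension formula gives $d_\delta\ge c|\delta|$ and $\sum_{|\delta|\le r}d_\delta^2\le Cr^{\dim G}$.

**2. Polynomials and characters.** We use two forms of the Remez inequality; see Borwein and Erdélyi (1995) and Nazarov (1994). A nonzero real polynomial $p$ of degree at most $k$ on $[0,1]$ satisfies
$$|\{y:|p(y)|\le s\|p\|_\infty\}|\le4s^{1/k}. \tag{3}$$
A nonzero Laurent polynomial $p=\sum_{|j|\le k}a_jz^j$ on the unit circle satisfies
$$|\{z:|p(z)|\le s\|p\|_\infty\}|\le Cs^{1/(2k)}. \tag{4}$$
In the first case we also have Markov's inequality $\|p'\|_\infty\le2k^2\|p\|_\infty$, and the Taylor coefficients of $p$ at any point of $[0,1]$ are at most $C^k\|p\|_\infty$. Łojasiewicz's inequality says that if $F$ and $\rho$ are continuous semialgebraic functions on a compact semialgebraic set, and $\rho$ vanishes wherever $F$ does, then $|F|\ge c|\rho|^C$.

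Fix a simple ideal of the Lie algebra of $G$, and let $V$ be its complexification. The adjoint action of $G$ on $V$ is unitary and irreducible, and its image $\bar G$ has no closed normal subgroups other than $\{e\}$ and $\bar G$. We write $g$ also for the operator it induces on $V$, and put
$$\rho(g)=\|g-I\|,\qquad\text{so that }\rho(g^{-1}g')=\|g-g'\|.$$
A polynomial on $G^q$ will mean a polynomial in the matrix entries of its $q$ arguments on $V$. These matrices are real orthogonal in a suitable basis, so the entries of their inverses have degree one.

Let $\varphi(z)$, $|z|=1$, be the circle subgroup given by the sum of the positive coroots. Let $e_+,e_-\in V$ be unit vectors for the highest and the lowest root. They are orthogonal, and there is an integer $w\ge1$ such that, for each sign $\sigma$,
$$\varphi(z)^\sigma=z^we_\sigma e_\sigma^*+(\text{terms in }z^j,\ -w\le j<w). \tag{5}$$

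LEMMA 1. *For fixed $q$, a nonzero polynomial $P$ on $G^q$ of degree at most $m$ satisfies $\mu_G^q\{|P|\le s\|P\|_\infty\}\le Cs^{c/m}$.*

PROOF. Choose circle subgroups of $G^q$ whose tangent vectors span its Lie algebra. Their product map is a submersion at the origin. Hence the image of the uniform measure dominates a multiple of the Haar measure near the identity. By repeating the list of circles, we obtain a product map $\Psi:\mathbb T^r\to G^q$ for which this domination holds on all of $G^q$. In particular, $\Psi$ is onto.

Now $P\circ\Psi$ is a Laurent polynomial of degree at most $Cm$ in each variable. Start at a point where its modulus is largest, and replace the coordinates one at a time by independent uniform ones. By (4), a given replacement multiplies the modulus by a factor at most $s^{1/r}$ with conditional probability at most $Cs^{c/m}$. The result follows. □

LEMMA 2. *Let $\sigma$ be a sign and let $h$ have law $\mu_G$.*

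(a) *If $y$ is a nontrivial reduced word of length at most $m$ in $x_1,x_2$, then $\mathbb P\{|e_\sigma^*ye_{-\sigma}|\le2^{-s}\}\le C2^{-cs/m}$. The same bound holds for $\mathbb P\{\rho(y)\le2^{-s}\}$.*

(b) $\mathbb P\{|e_\sigma^*he_\sigma|\le2^{-s}\}\le C2^{-cs}$.

(c) *There is $C_1$ such that if $L\ge1$ and $\rho(g)>2^{-L}$, then $\mathbb P\{|ghe_\sigma\wedge he_\sigma|\le2^{-C_1L}\}\le2^{-L}$.*

PROOF. By irreducibility, a matrix coefficient of $V$ formed with two nonzero vectors is a nonzero analytic function on $G$. With Lemma 1 this gives (b). It also allows us to fix $g_1,g_2$ such that any two vectors taken from different pairs among $\{e_\pm\}$, $\{g_1e_\pm\}$, $\{g_2e_\pm\}$ have a nonzero inner product.

Substitute $x_i=g_i\varphi(z)g_i^{-1}$ in $e_\sigma^*ye_{-\sigma}$. Since $y$ is reduced, (5) shows that the top coefficient is a product of at most $m+1$ factors, each equal to $1$ or to one of these inner products. So the supremum of $|e_\sigma^*ye_{-\sigma}|$ over $G^2$ is at least $c^{m+1}$. Lemma 1 and the inequality $|e_\sigma^*ye_{-\sigma}|\le\rho(y)$ give (a).

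The polynomial $F(g)=\int|ghe_\sigma\wedge he_\sigma|^2dh$ vanishes exactly when $g$ preserves every line $\mathbb Che_\sigma$. Such elements form a proper closed normal subgroup of $\bar G$, which is trivial. Thus $F\ge c\rho^C$, and Lemma 1 in the variable $h$ gives (c). □

We say that $\delta$ is attached to $V$ if the component of its highest weight in the chosen ideal has length at least $|\delta|/\dim G$. Every $\delta$ is attached to some $V$.

LEMMA 3. *There is $\beta\in(0,1)$ such that $|\psi_\delta(g)|\le C|\delta|^{-\beta}$ whenever $\delta$ is attached to $V$ and $\rho(g)\ge|\delta|^{-\beta}$.*

PROOF. On the universal cover, $\psi_\delta$ is a product of normalized characters of the simple factors, each of modulus at most $1$. We may therefore assume that $G$ is simple.

Let $\Delta\ge0$ be the squared modulus of the Weyl denominator. It is a polynomial, being up to sign a coefficient of the characteristic polynomial of $g-I$ on $V$. Weyl's character formula gives $|\psi_\delta|\le C|\delta|^{-1}\Delta^{-1/2}$.

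Put $q=\dim G$ and $g(h)=\prod_{i=1}^qh_igh_i^{-1}$ for $h\in G^q$. By Ragozin (1972), a convolution of $q$ nonatomic conjugate invariant measures on $G$ is absolutely continuous. Hence $\int\Delta(g(h))\,dh>0$ when $\rho(g)>0$, and so this integral is at least $c\rho(g)^C$. If $\beta$ is small, it is at least $c|\delta|^{-1/2}$. By Lemma 1, $\Delta(g(h))\ge|\delta|^{-1}$ outside a set of measure $C|\delta|^{-c}$. Now (2) gives
$$|\psi_\delta(g)|^q=\Big|\int\psi_\delta(g(h))\,dh\Big|\le C|\delta|^{-1/2}+C|\delta|^{-c},$$
and it remains to decrease $\beta$. □

**3. Values of polynomials at a random point.** In this section $\mathbb R^D$ has the maximum norm, and constants depend only on $D$. Let $\nu$ be a finitely supported measure, of total mass at most $1$, on the polynomials $f:[0,1]\to\mathbb R^D$ of degree at most $k$ with $\|f\|_\infty\le1$. Sets of pairs $(f,x)$ are measured by the product of $\nu$ and the Lebesgue measure on $[0,1]$.

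THEOREM 1. *Let $H\ge Ck^8$ be an integer. Assume that every set of polynomials of diameter at most $2^{-H}$ in the supremum norm has $\nu$-measure at most $2^{-H}$. Then, outside a set of pairs $(f,x)$ of measure at most $2^{-cH/k^6}$,*
$$\nu\{g: g(x)\text{ and }f(x)\text{ lie in the same dyadic cube of side }2^{-3H}\}\le2^{-H/10}.$$

REMARK 1. Evaluation at $x$ is a projection along the moment curve. In fixed degree, sharp theorems on such projections are due to Käenmäki, Orponen and Venieri (2017) in $\mathbb R^3$, and to Gan, Guo and Wang (2024) in all dimensions, the latter by decoupling. We need the degree to grow like a power of $H$. Our proof uses information over short ranges of scales, an idea familiar from Hochman and Shmerkin (2012).

For a partition $\mathcal P$ of the support of $\nu$, let $\mathcal P(f)$ be the cell containing $f$. Define the nonnegative functions of $f$
$$I(\mathcal P)=-\log\nu(\mathcal P(f)),\qquad I(\mathcal P|\mathcal Q)=I(\mathcal P\vee\mathcal Q)-I(\mathcal Q).$$
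If $\mathcal R$ refines $\mathcal Q$, then
$$\nu\{I(\mathcal P|\mathcal R)>I(\mathcal P|\mathcal Q)+\lambda\}\le2^{-\lambda}. \tag{6}$$
If each cell of $\mathcal Q$ meets at most $K$ cells of $\mathcal P$, then
$$\nu\{I(\mathcal P|\mathcal Q)>\log K+\lambda\}\le2^{-\lambda}. \tag{7}$$
Indeed, summation over cells shows that $2^{I(\mathcal P|\mathcal R)-I(\mathcal P|\mathcal Q)}$ and $2^{I(\mathcal P|\mathcal Q)}$ have integrals at most $1$ and $K$, respectively.

Let $x\in[0,1]$ and let $m,r\ge0$ be integers. Let $\mathcal X_m$ be the partition according to the dyadic cube of side $2^{-m}$ containing $f(x)$. Let $\mathcal Y_{r,m}$ be the partition according to the dyadic cubes of side $2^{-m}$ containing the $k$ vectors
$$A_j(f,x)=2^{-rj}f^{(j)}(x)/j!,\qquad 1\le j\le k.$$
For fixed $m$ and a positive multiple $b$ of $4k$, put
$$\begin{aligned}S_r&=I(\mathcal X_{m+b}\,|\,\mathcal X_m\vee\mathcal Y_{r,m+b}),\\ S_r'&=I(\mathcal X_{m+b}\,|\,\mathcal X_m\vee\mathcal Y_{r,m}),\\ \Phi_r&=I(\mathcal Y_{r,m+b/4}\,|\,\mathcal X_m\vee\mathcal Y_{r,m}).\end{aligned}$$
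The next lemma says that when the possible values are sparse, the value $f(x)$ reveals something about the nonconstant part of $f$.

LEMMA 4. *Let $k^2+\log b\le\lambda\le cb$. Outside a set of pairs $(f,x)$ of measure at most $C2^{-\lambda}$, the inequality $S_r\le b/5$ implies*
$$\min\{\Phi_r,\,b/(4k)\}\le S_r'-S_r+C\lambda .$$

PROOF. It suffices to take $x=x_0+2^{-r}y$, where $x_0$ is a fixed multiple of $2^{-r}$ and $y$ is uniform in $[0,1]$. Put $\mathcal P_{p,q}(x)=\mathcal X_{m+p}\vee\mathcal Y_{r,m+q}$. With $A_0(f,x)=f(x)$, we have
$$A_j(f,x)=\sum_{i\ge j}\binom ijy^{i-j}A_i(f,x_0).$$
Hence, for $p\le q$, each cell of either of $\mathcal P_{p,q}(x)$ and $\mathcal P_{p,q}(x_0)$ meets at most $2^{Ck^2}$ cells of the other. The same is true of $\mathcal P_{b,0}(x)$ and $\mathcal E=\mathcal P_{0,0}(x_0)\vee\mathcal X_{m+b}(x)$.

Let $S^0$ and $\Phi^0$ be the values of $S_r$ and $\Phi_r$ at $x_0$, and let $Z$ be the cell of $f$ in $\mathcal P_{0,0}(x_0)$. By (7), outside a set of measure $C2^{-\lambda}$,
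$$|S_r-S^0|+|\Phi_r-\Phi^0|+\Big|S_r'-\log\frac{\nu(Z)}{\nu(\mathcal E(f))}\Big|\le C\lambda. \tag{8}$$
We may thus restrict attention to those $f$ for which $s=\lfloor S^0(f)\rfloor\le b/4-1$.

Let $Y$ range over the cells of $\mathcal P_{0,b}(x_0)$ in $Z$. Call a cell $F$ of $\mathcal P_{b,b}(x_0)$ admissible if $\lfloor S^0\rfloor=s$ on $F$. Each $Y$ contains at most $2^{s+1}\le2^{b/4}$ admissible cells, each of measure at most $2^{-s}\nu(Y)$. Let $E$ be the part of $\mathcal E(f)$ lying in admissible cells. Apply (7) to the partition according to $\min\{\lfloor S^0\rfloor,b\}$. Outside a set of measure $2^{-\lambda}$, it gives
$$\nu(\mathcal E(f))\le2^{C\lambda}\nu(E). \tag{9}$$
The values at $x_0$ of any two members of $E\cap Y$ differ by at most $(k+1)2^{-m-b}$. Therefore
$$\nu(E\cap Y)\le(k+3)^D2^{-s}\nu(Y). \tag{10}$$
It remains to estimate the total measure of the cells $Y$ which meet $E$.

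Call $Y$ near if it contains a $g$ with $|A_j(g-f,x_0)|\le2^{-m-b/4}$ for all $j\ge1$. The near cells lie in the union of the at most $3^{Dk}$ cells of $\mathcal P_{0,b/4}(x_0)$ in $Z$ which are equal or adjacent to that of $f$. Adjacency is symmetric, so the measure of this union, divided by the measure of the cell of $f$, has $\nu$-integral at most $3^{Dk}$. Outside a set of measure $2^{-\lambda}$, the near cells thus have total measure at most $2^{C\lambda-\Phi^0}\nu(Z)$.

Suppose $Y$ is not near, and choose $g_Y\in Y$. Some coordinate $p_Y(y)$ of $2^m(g_Y-f)(x_0+2^{-r}y)$ has a nonconstant coefficient of modulus greater than $2^{-b/4}$. Then $\|p_Y'\|_\infty\ge C^{-k}2^{-b/4}$. By (3), the set
$$K_Y=\{y:|p_Y'(y)|\le2\cdot2^{-b/2}\}$$
has measure at most $C2^{-b/(4k)}$.

For each admissible $F\subset Y$, choose $g_F\in F$ and form $p_F$ in the same way, with the same coordinate. We have $\|p_F'-p_Y'\|_\infty\le k^22^{-b}$, so $|p_F'|\ge2^{-b/2}$ off $K_Y$. If $F$ meets $E$, then $|p_F(y)|\le(k+2)2^{-b}$. A nonconstant polynomial of degree at most $k$ takes each value at most $k$ times. So the set of such $y$ outside $K_Y$ has measure at most $2k(k+2)2^{-b/2}$.

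Summing over $F$, we see that $Y$ meets $E$ with probability at most $Ck^22^{-b/(4k)}$. By Chebyshev's inequality, outside a set of $y$ of measure $2^{-\lambda}$, the cells which are not near and meet $E$ have total measure at most $2^{C\lambda-b/(4k)}\nu(Z)$. With (9) and (10), this gives
$$\nu(\mathcal E(f))\le2^{C\lambda-s}\big(2^{-\Phi^0}+2^{-b/(4k)}\big)\nu(Z),$$
and the lemma follows from (8). □

PROOF OF THEOREM 1. Let $\kappa>0$ be a small constant, and put
$$a=\lfloor\kappa H/k^4\rfloor,\qquad b=4ka,\qquad\lambda=\kappa b/k^3 .$$
If the constant in $H\ge Ck^8$ is large in terms of $\kappa$, then $\lambda\ge2\kappa^2H/k^6\ge k^2+10\log H$. Choose a multiple $R$ of $b$ in $[4H,5H]$. We will use (6), (7) and Lemma 4 for at most $CH^2$ choices of the parameters. The exceptional sets have total measure at most $2^{-\lambda/2}$. Fix $(f,x)$ outside them, and suppose that $I(\mathcal X_{3H})<H/10$.

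The interval $[2H,3H]$ contains $\lfloor H/b\rfloor\ge0.9H/b$ consecutive intervals $[m,m+b]$. For one of them, $I(\mathcal X_{m+b}|\mathcal X_m)\le b/9$. Fix this $m$. By (6), $S_r\le b/9+\lambda\le b/5$ for all $r\le R+b$.

Since $\mathcal Y_{r,m}$ refines $\mathcal Y_{r+b,m+b}$, (6) also gives $S_r'\le S_{r+b}+\lambda$. By Lemma 4,
$$\min\{\Phi_r,\,b/(4k)\}\le S_{r+b}-S_r+C\lambda .$$
By (7), $\Phi_r\le Dkb$, so $\Phi_r$ is at most $4Dk^2$ times the left side. Sum over $r=a,2a,\dots,R$. There are at most $20kH/b$ terms, and the differences telescope in $4k$ residue classes. Hence
$$\sum_r\Phi_r\le Ck^2(kb+k\lambda H/b)\le C\kappa H .$$

Put $I_r=I(\mathcal X_m\vee\mathcal Y_{r,m})$. Since $\mathcal Y_{r,m+b/4}$ refines $\mathcal Y_{r-a,m}$, we have $I_{r-a}\le I_r+\Phi_r$. Thus $I_0\le I_R+C\kappa H$.

For $r=R$, all the vectors $A_j$, $j\ge1$, are smaller than $C^k2^{-4H}<2^{-m}$. So $\mathcal Y_{R,m}$ has at most $2^{Dk}$ cells, and $I_R\le H/10+Dk+\lambda$. For small $\kappa$ it follows that $I_0<H$. But a cell of $\mathcal X_m\vee\mathcal Y_{0,m}$ has diameter at most $(k+1)2^{-2H}\le2^{-H}$, so $I_0\ge H$ by hypothesis. This contradiction proves the theorem. □

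**4. Words in a new generator.** A finitely supported probability measure $\nu$ on $G$ will be called $(L,\ell)$-spread if
$$\nu\times\nu\{(u,u'):\rho(u^{-1}u')\le2^{-L}\}\le2^{-\ell}.$$
From now on $N$ is a sufficiently large integer, and
$$N^{1/2}\le L\le N,\qquad(\log N)^2\le\ell\le L. \tag{11}$$
Let $\mathcal S$ be the set of nontrivial reduced words in $x_1,x_2$ of length at most $2\lceil10\log N\rceil$.

In this section $x=x_i$ for some $i\ge3$, and $\nu$ is the image in $G$ of a fixed finitely supported probability measure on the words in $x_1,\dots,x_{i-1}$. A *pattern* of length $m$ consists of signs $\sigma_1,\dots,\sigma_m$ and words $y_0,\dots,y_m\in\mathcal S\cup\{e\}$, such that $y_j\ne e$ whenever $1\le j<m$ and $\sigma_j\ne\sigma_{j+1}$. Given a pattern and $u_1,\dots,u_m\in G$, put
$$W=y_0\,(x^{\sigma_1}u_1x^{\sigma_1})\,y_1\,(x^{\sigma_2}u_2x^{\sigma_2})\cdots(x^{\sigma_m}u_mx^{\sigma_m})\,y_m. \tag{12}$$
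No $u_j$ stands between $x$ and $x^{-1}$, so no cancellation occurs when $u_j$ is close to $e$.

We may write $x=h\varphi(z)h'$, where $h,h'$ have law $\mu_G$, $z$ is uniform on the circle, and these three are independent of each other and of $x_1,\dots,x_{i-1}$. Then $W$ is a Laurent polynomial in $z$ of degree at most $2mw$, with values in $\mathrm{End}(V)$. We study it through its top coefficient, as is done in the theory of identities with constants; see Tomanov (1985).

LEMMA 5. *There is $C_2\ge1$ with the following property. Let $1\le k\le L^{1/2}$ be an integer. Outside an event of probability at most $N^{-4}$ which does not involve $z$, if $\nu$ is $(L,\ell)$-spread, then there is a set $\Omega$ with $\nu(\Omega)\ge1-2^{-cL/k}$ such that*
$$\nu^m\{(u_1,\dots,u_m)\in\Omega^m:\|W-F\|_\infty\le2^{-C_2L}\}\le2^{-m\ell/4} \tag{13}$$
*for every pattern of length $m\le4k$ and every function $F$ from the circle to $\mathrm{End}(V)$.*

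PROOF. By (5), the coefficient of $z^w$ in $x^\sigma$ is $\xi_\sigma\eta_\sigma^*$, where
$$\xi_+=he_+,\quad\eta_+=h'^{-1}e_+,\quad\xi_-=h'^{-1}e_-,\quad\eta_-=he_- .$$
For fixed $u$, the variable $\eta_\sigma^*u\xi_\sigma$ has the law considered in Lemma 2(b). For $y\in\mathcal S$, the variable $\eta_\sigma^*y\xi_{-\sigma}$ has the law considered in Lemma 2(a), because simultaneous conjugation preserves the law of $(x_1,x_2)$. Note that $|\mathcal S|\le N^C$ and $L/k\ge N^{1/4}$. By Lemma 2, a union bound and Chebyshev's inequality, outside an event of probability $N^{-4}$ the following hold when $\nu$ is $(L,\ell)$-spread.

(i) $|\eta_\sigma^*y\xi_{\sigma'}|\ge2^{-L/k}$ for all $y\in\mathcal S$ and all signs, and also for $y=e$ if $\sigma=\sigma'$.

(ii) The set $\Omega$ of those $u$ with $|\eta_\sigma^*u\xi_\sigma|\ge2^{-L/k}$ for both signs has $\nu(\Omega)\ge1-2^{-cL/k}$.

(iii) $\nu\times\nu\{|u\xi_\sigma\wedge u'\xi_\sigma|\le2^{-C_1L}\}\le2^{-\ell/2}$ for both signs.

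For (iii), we used that the mean of the left side over $h,h'$ is at most $2^{-\ell}+2^{-L}$, by Lemma 2(c).

Take $C_2=C_1+9$ and fix $u_1,\dots,u_{j-1}$. Suppose that both $u_j$ and $u_j'$ can be continued to tuples in the set in (13). Remove from the two words their common initial part, which ends just before $u_j$ and is unitary on the circle. The remaining parts differ by at most $2\cdot2^{-C_2L}$ on the circle, and hence so do their top coefficients. These coefficients are
$$\alpha\,u_j\xi_{\sigma_j}\eta_{\sigma_m}^*y_m\quad\text{and}\quad\alpha'u_j'\xi_{\sigma_j}\eta_{\sigma_m}^*y_m,$$
where $\alpha$ and $\alpha'$ are products of at most $8k$ of the scalars in (i) and (ii). Thus $|\alpha|\ge2^{-8L}$, and
$$|u_j\xi_{\sigma_j}\wedge u_j'\xi_{\sigma_j}|\le2\cdot2^{8L-C_2L}\le2^{-C_1L}.$$
By (iii), the set of possible $u_j$ has $\nu$-measure at most $2^{-\ell/4}$. Applying this for $j=1,\dots,m$ proves (13). □

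PROPOSITION 1. *There is $K\ge2$ with the following property. Let $k=\lceil\sqrt{L/\ell}\,\rceil$. Choose a pattern of length between $2k$ and $4k$ according to any fixed law, and independently choose independent $u_j$ with law $\nu$. Let $\tilde\nu$ be the resulting law of $W$ in $G$, for given $x_1,\dots,x_i$. Outside an event of probability at most $N^{-3}$, if $\nu$ is $(L,\ell)$-spread, then $\tilde\nu$ is $(KL,\sqrt{L\ell}/K)$-spread.*

PROOF. Work outside the event of Lemma 5, and let $W,W'$ be two independent choices. By conditioning on $W'$ and on the pattern of $W$, we see that $\|W-W'\|_\infty\le2^{-C_2L}$ has probability at most $4k2^{-cL/k}+2^{-k\ell/2}$.

For every other pair, apply (4) to a suitable matrix coefficient of $W-W'$. It shows that $\|W(z)-W'(z)\|\le2^{-(C_2+1)L}$ only on a set of $z$ of measure at most $C2^{-cL/k}$. Both $k\ell$ and $2L/k$ are at least $\sqrt{L\ell}\ge N^{1/4}$. So the mean over $z$ of
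$$\tilde\nu\times\tilde\nu\{\rho(u^{-1}u')\le2^{-(C_2+1)L}\}$$
is at most $2^{-c\sqrt{L\ell}}$. Chebyshev's inequality completes the proof. □

The next step makes the ratio of the two parameters bounded, at the price of discarding a small part of the measure.

PROPOSITION 2. *Let $H=\lceil2C_2L\rceil$ and $k=\lceil4H/\ell\rceil$, and assume $k\le L^{1/9}$. Outside an event of probability at most $N^{-3}$, if $\nu$ is $(L,\ell)$-spread, then the law of $W=(xu_1x)\cdots(xu_kx)$ under $\nu^k$ is a sum $\nu'+\nu''$ of positive measures with*
$$\nu''(G)\le2^{-cL/k^6},\qquad\sup_{g\in G}\nu'\{g':\rho(g^{-1}g')\le2^{-3H}\}\le C2^{-H/10}.$$

PROOF. Again work outside the event of Lemma 5. Write
$$z=z_0\,\frac{1+\sqrt{-1}\,y}{1-\sqrt{-1}\,y},$$
with $z_0$ uniform on the circle and $y$ independent and uniform in $[0,1]$, and fix $z_0$. Then
$$f(y)=[(1+y^2)/2]^{2kw}\,W(z)$$
is a polynomial of degree at most $4kw$ with values in $\mathrm{End}(V)=\mathbb R^D$, and its coordinates are bounded by $1$.

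If two such polynomials differ by at most $2^{-H}$, then the corresponding words differ by at most $C^k2^{-H}$ on a quarter of the circle. By (4), they differ by at most $C^k2^{-H}\le2^{-C_2L}$, with a larger $C$, on the whole circle. Since $k\ell/4\ge H$, (13) shows that the image of $\nu^k|_{\Omega^k}$ satisfies the hypotheses of Theorem 1, with $4kw$ in place of $k$.

By Chebyshev's inequality, for all $y$ outside a set of measure $2^{-cL/k^6}$, the exceptional $f$ have measure at most $2^{-cL/k^6}$. Let $\nu''$ be the contribution of these and of the tuples outside $\Omega^k$. The remaining tuples give mass at most $2^{-H/10}$ to each dyadic cube of side $2^{-3H}$ for $f(y)$. The condition $\|W(z)-g\|\le2^{-3H}$ confines $f(y)$ to at most $3^D$ such cubes. □

**5. Almost invariant vectors.** An almost invariant vector may be moved far by the long words of Section 4. We now show that it is nearly fixed by suitable signed combinations of them.

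Regard $x_1,x_2,\dots$ as free generators of a free group. An element $T$ of its real group ring will be called a contraction if it has norm at most $1$ in every unitary representation. We write $T^*$ for the element obtained by inverting all words, and $|T|$ for the measure formed by the absolute values of the coefficients. Contractions satisfy
$$|TT'v-v|\le|Tv-v|+|T'v-v|. \tag{14}$$

LEMMA 6. *Let $T=T^*$ be a contraction with $|T|\le2^\omega\nu$, where $\omega\ge0$ and $\nu$ is a finitely supported probability measure. Let $x$ be a generator and let $1\le k\le N$. There is a self-adjoint contraction $\tilde T$ with the following properties.*

(a) *$|\tilde T|\le2^{4k(\omega+1)}\tilde\nu$, where $\tilde\nu$ is the law of the word* (12) *for a random pattern of length between $2k$ and $4k$ and independent $u_j$ with law $\nu$.*

(b) *If a unit vector $v$ in a unitary representation is moved at most $\varepsilon$ by each of $x_1,x_2,x$, then*
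$$|\tilde Tv-v|\le4|Tv-v|+C\varepsilon\log N+N^{-6}.$$

REMARK 2. What matters is that the factor $4$ in (b) does not depend on $k$. The polynomial $p$ below is the usual majority vote, used for operators by Marriott and Watrous (2005). The use of Markov's inequality is in the spirit of the polynomial method of Chen, Garza-Vargas, Tropp and van Handel (2024).

PROOF OF LEMMA 6. Put
$$p(s)=\sum_{j=k}^{2k}\binom{2k}js^{2j}(1-s^2)^{2k-j}=\sum_{m=2k}^{4k}a_ms^m .$$
Then $\sum|a_m|\le3^{2k}\le2^{4k}$. For $|s|\le1$, the number $1-p(s)$ is the probability of more than $k$ failures in $2k$ trials with failure probability $1-s^2$. Hence
$$0\le p(s)\le1,\qquad1-p(s)\le2(1-s^2)\le4(1-s). \tag{15}$$

Let $P$ be the uniform measure on the $M=2^{\lceil10\log N\rceil}$ positive words of length $\lceil10\log N\rceil$ in $x_1,x_2$. For real $s$ define the self-adjoint elements
$$Q_s=(1-s)P^*P+se,\qquad X=\tfrac12(xTx+x^{-1}Tx^{-1}),\qquad F(s)=\sum_ma_mQ_s(XQ_s)^m .$$
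For $0\le s\le1$, $Q_s$ is a positive contraction in any unitary representation, and there
$$F(s)=Q_s^{1/2}\,p\big(Q_s^{1/2}XQ_s^{1/2}\big)\,Q_s^{1/2}. \tag{16}$$
Thus $\|F(s)\|\le1$ on $[0,1]$. Since $F$ is a polynomial in $s$ of degree at most $5N$, repeated use of Markov's inequality for the real polynomials $v^*F(s)v$ gives $\|F^{(j)}(0)\|\le(50N^2)^j$. At $s_*=-1/(M-1)$, Taylor's formula therefore gives $\|F(s_*)-F(0)\|\le N^{-7}$. Hence
$$\tilde T=F(s_*)/(1+N^{-7})$$
is a self-adjoint contraction, and $\|\tilde T-F(0)\|\le N^{-6}$.

The measure $P^*P$ has mass $1/M$ at $e$, and the choice of $s_*$ removes exactly this atom. So $Q_{s_*}$ is a probability measure on $\mathcal S$. Expanding $F(s_*)$ gives (a), where the length $m$ is chosen with probability proportional to $|a_m|$, the signs are uniform, and the $y_j$ have law $Q_{s_*}$.

For (b), note that $|Xv-v|\le|Tv-v|+2\varepsilon$ and $|Q_0^{1/2}v-v|\le|Q_0v-v|\le C\varepsilon\log N$. By (15) and the spectral theorem, $|p(B)v-v|\le4|Bv-v|$ for every self-adjoint operator $B$ of norm at most $1$. Now apply (14) to (16) with $s=0$. □

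We can now prove our main result.

THEOREM 2. *Let $G$ be a compact connected semisimple Lie group. There are $n_0$ and $C$, depending only on $G$, such that the following hold for almost every sequence $x_1,x_2,\dots$.*

(a) *For each $n\ge n_0$ there is $c=c(x_1,\dots,x_n)>0$ such that, with $\theta_n=2^{n_0-n}$,*
$$\gamma_n(\delta)\ge c\,[\log(2+|\delta|)]^{-\theta_n}\qquad\text{for all }\delta\in\mathrm{Irr}(G)_+ .$$

(b) *For all but finitely many $\delta$,*
$$\gamma_n(\delta)\ge(\log\log|\delta|)^{-C}\qquad\text{with }n=n_0+\lfloor\log\log\log|\delta|\rfloor .$$

PROOF. Fix $V$, a large $N$, and an integer $J$ with $5\le J\le\log\log N$. Let $\Lambda$ be the set of $\delta$ attached to $V$ with $2^N\le|\delta|<2^{N+1}$. We will find a constant $q$ such that, outside an event of probability at most $(J+3)N^{-3}$,
$$\gamma_{J+3+q}(\delta)\ge N^{-14\cdot2^{-J}}(\log N)^{-C}\qquad\text{for all }\delta\in\Lambda. \tag{17}$$
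All constants are independent of $J$. Note that $2^J\le\log N$, so the $J$th power of a constant is at most a fixed power of $\log N$.

We first choose the parameters. Fix a constant $C_3\ge2$ such that $(10K)^J\le(\log N)^{C_3-1}$ for all such $J$, and put
$$L_j=K^{j-J}\frac{\beta N}{10C_2},\qquad\ell_0=\big\lceil N^{6\cdot2^{-J}}(\log N)^{C_3}\big\rceil,\qquad\ell_{j+1}=\frac{\sqrt{L_j\ell_j}}K .$$
Then $\ell_0\le N^{1/5}$ and $N^{1/2}\le L_j\le N$ for $0\le j\le J$. The ratios $R_j=L_j/\ell_j$ satisfy $R_{j+1}=K^2\sqrt{R_j}$ and $K^4\le R_0\le N$. Hence
$$K^4\le R_j\le K^4N^{2^{-j}}. \tag{18}$$
In particular, $\ell_j$ increases with $j$, and (11) holds for each pair $(L_j,\ell_j)$.

Next we construct contractions $T_j$. Let $P_0$ be the uniform measure on the positive words of length $\ell_0$ in $x_1,x_2$. Put $T_0=\nu_0=P_0^*P_0$ and $\omega_0=0$. By Lemma 2(a), all nontrivial reduced words $y$ of length at most $4\ell_0$ satisfy $\rho(y)>2^{-L_0}$, except with probability at most $C3^{4\ell_0}2^{-cL_0/\ell_0}\le N^{-3}$. [An estimate of this kind goes back to Kaloshin and Rodnianski (2001).] The atoms of $\nu_0$ in the free group are at most $2^{-\ell_0}$, so its image in $G$ is then $(L_0,\ell_0)$-spread.

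For $0\le j<J$, obtain $T_{j+1}$ and $\nu_{j+1}$ from $T_j$ and $\nu_j$ by Lemma 6, with $x=x_{j+3}$ and $k=k_j=\lceil\sqrt{R_j}\,\rceil$. Thus $|T_j|\le2^{\omega_j}\nu_j$, where $\omega_{j+1}=4k_j(\omega_j+1)$. By Proposition 1, the image of $\nu_J$ in $G$ is $(L_J,\ell_J)$-spread, except with probability at most $(J+1)N^{-3}$. Since $\omega_{j+1}+1\le5k_j(\omega_j+1)$ and $k_j\le2K\ell_{j+1}/\ell_j$,
$$\frac{\omega_J}{\ell_J}\le\frac{(10K)^J}{\ell_0}\le\frac{N^{-6\cdot2^{-J}}}{\log N}. \tag{19}$$

Now apply Proposition 2 to $\nu_J$ and $x=x_{J+3}$. Here $H=\lceil\beta N/5\rceil$, and by (18), $k=\lceil4H/\ell_J\rceil\le CN^{2^{-J}}\le L_J^{1/9}$. Consider the contraction
$$\Theta=(xT_Jx)^k .$$
As a signed measure on $G$, it satisfies $|\Theta|\le2^\omega(\nu'+\nu'')$ with $\omega=k\omega_J$. Since $k\ell_J\le CN$, (19) gives
$$\omega\le\frac{CN}{k^6\log N}.$$
We may therefore write $\Theta=\Theta'+\Theta''$, where $|\Theta'|\le2^\omega\nu'$ and $\Theta''$ has total variation at most $2^{\omega-cN/k^6}\le1/N$.

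For $\delta\in\Lambda$ put $A_\delta=\int U^\delta d\Theta'$. We have $2^{-3H}\ge|\delta|^{-\beta}$. By Lemma 3 and Proposition 2,
$$\begin{aligned}d_\delta^{-1}\mathrm{Trace}(A_\delta^*A_\delta)&=\iint\psi_\delta(g^{-1}g')\,\Theta'(dg)\,\Theta'(dg')\\&\le C2^{2\omega}\big(2^{-H/10}+2^{-\beta N}\big)\le2^{-\beta N/100}.\end{aligned}$$
The generators $x_{J+4},x_{J+5},\dots$ are independent of everything used so far. Put
$$B_\delta=A_\delta U^\delta(x_{J+4})A_\delta\cdots U^\delta(x_{J+3+q})A_\delta .$$
By (2), the mean of $\mathrm{Trace}(B_\delta^*B_\delta)$ over these $q$ generators is at most $d_\delta2^{-(q+1)\beta N/100}$. Since $\sum_{\delta\in\Lambda}d_\delta\le2^{CN}$, we can fix $q=q(G)$ so that the sum of these means is at most $2^{-N}$. Outside a further event of probability $4\cdot2^{-N}$, we then have $\|B_\delta\|\le1/2$ for all $\delta\in\Lambda$.

Suppose that none of the exceptional events occurs. Let $\delta\in\Lambda$, and let $v$ be a unit vector which is moved at most $\varepsilon$ by each of $U^\delta(x_1),\dots,U^\delta(x_{J+3+q})$. We have $|T_0v-v|\le2\ell_0\varepsilon$. By Lemma 6(b) and (14),
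$$|\Theta v-v|\le Ck4^J(\ell_0\varepsilon+N^{-6}).$$
The matrix $A_\delta$ differs by at most $1/N$ in norm from the contraction $U^\delta(\Theta)$. Using (14) once more,
$$\tfrac12\le|B_\delta v-v|\le Ck4^J\ell_0\,\varepsilon+C/N .$$
Thus $\varepsilon\ge N^{-7\cdot2^{-J}}(\log N)^{-C}$, which proves (17).

The exceptional probabilities are summable over $N$, $J$ and $V$. By the Borel–Cantelli lemma, almost surely (17) holds for all large $N$ and all $J$ and $V$ under consideration. Put $n_0=q+8$. Taking $J=\lfloor\log\log N\rfloor$ gives (b), because then $N^{2^{-J}}\le4$, and $\gamma_n$ increases with $n$.

Taking $J=n-n_0+5$ gives the exponent $14\cdot2^{-J}=7\theta_n/16$. This proves the inequality in (a) for all but finitely many $\delta$. Let $G_n$ be the closed subgroup generated by $x_1,\dots,x_n$. Only finitely many $\delta$ have a nonzero $G_n$-fixed vector, so $L^2(G/G_n)$ is finite dimensional by the Peter–Weyl theorem. As $G$ is connected, $G_n=G$. Hence $\gamma_n(\delta)>0$ for the remaining $\delta$ also, and (a) follows. □

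**6. Application to Lévy processes.** Let $W_1$ denote the Wasserstein distance for a bi-invariant Riemannian metric on $G$. In the next theorem, the exceptional null set does not depend on the process, and the diffusion part, the drift and the other jumps are arbitrary. The constants may depend on the sequence and on the process.

THEOREM 3. *For almost every sequence $x_1,x_2,\dots$, every Lévy process in $G$ with Lévy measure $\Pi$ and laws $\mu_t$ has the following properties for $t\ge2$ and $\delta\in\mathrm{Irr}(G)_+$.*

(a) *If $n\ge n_0$ and $\Pi(\{x_i\})>0$ for $i\le n$, then*
$$\|\mu_t(U^\delta)\|\le\exp\{-ct\,[\log(2+|\delta|)]^{-\theta_n}\},\qquad W_1(\mu_t,\mu_G)\le C\exp\big(-ct^{1/(1+\theta_n)}\big).$$

(b) *If $\Pi(\{x_i\})\ge a^i$ for all $i$ and some $a\in(0,1)$, then*
$$\|\mu_t(U^\delta)\|\le\exp\{-ct\,[\log\log(4+|\delta|)]^{-C}\},\qquad W_1(\mu_t,\mu_G)\le C\exp\big[-ct/(\log t)^C\big].$$

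PROOF. As in Liao (2004), Section 2, $\mu_t(U^\delta)=e^{tB}$, where $B$ is the generator of the process applied to $U^\delta$ at $e$. In Hunt's formula for $B$, the second order part is a negative semidefinite matrix, while the drift and the compensating terms are skew-Hermitian. The $x_i$ are almost surely distinct. So for a unit vector $v$ and every $n$,
$$\mathrm{Re}\,v^*Bv\le-\frac12\int|U^\delta(g)v-v|^2\,\Pi(dg)\le-\frac12\gamma_n(\delta)\min_{i\le n}\Pi(\{x_i\}).$$
By differentiating $|e^{tB}v|^2$, we obtain the bounds on $\|\mu_t(U^\delta)\|$ from Theorem 2. In case (b) we use the value of $n$ in Theorem 2(b), for which $a^n\ge c(\log\log|\delta|)^{-C}$. The finitely many exceptional $\delta$ are covered by Theorem 2(a).

The smoothing inequality of Borda (2021), Theorem 1, implies that for $r\ge1$,
$$W_1(\mu_t,\mu_G)\le\frac Cr+Cr^{(\dim G)/2}\max_{|\delta|\le r}\|\mu_t(U^\delta)\| .$$
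Take $\log r=c't^{1/(1+\theta_n)}$ in case (a) and $\log r=c't/(\log t)^C$ in case (b), with $c'$ sufficiently small. □

EXAMPLE. Let $G=SU(2)$, and let $g_t$ be the compound Poisson process which jumps by each of $x_1,\dots,x_n$ at rate one. Its laws are purely atomic, so there is no convergence in total variation. Varjú's estimate gives $W_1(\mu_t,\mu_G)\le C\exp(-ct^{1/3})$. By Theorem 3, if $0<\epsilon<1$ and $n\ge n_0+\log(1/\epsilon)$, then for almost every choice of the jumps,
$$c\,e^{-4nt/3}\le W_1(\mu_t,\mu_G)\le C\exp(-ct^{1-\epsilon}).$$
The lower bound holds because $\mu_t$ has an atom of mass at least $e^{-nt}$ at the identity and $\dim G=3$. Thus the power of $t$ in the upper bound approaches the best possible value as $n$ grows.
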